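\documentclass{article}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{dsfont}
\usepackage[margin=1.0in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathds{R}}
\newcommand{\len}{\mathcal{L}}
\newcommand{\inter}{\mathrm{int}\,}

\title{The level-set flow of every compact planar set is smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an arbitrary compact subset of the plane becomes smooth instantly under level-set flow. At each positive time every component is a smooth closed curve, a domain with smooth boundary, or one of finitely many points. Lauer had proved this for locally-connected continua, and Lam and Lauer for the topologist's sine curve. Our main estimate says that if two closed curves bound an annulus of area $A$, then either one controls the length and curvature of the other after time $A/\pi$. This threshold is optimal, and the estimate establishes for closed curves a form of the delayed regularity principle proposed by Sobnack and Topping.
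\end{abstract}


\section{Introduction}

Level-set flow, introduced by Chen-Giga-Goto~\cite{CGG} and Evans-Spruck~\cite{ES}, assigns to each compact set $K\subset\R^2$ an evolution $K_t$ that extends curve shortening flow (the definition is recalled in Section~\ref{sec_lsf}). Since nothing is assumed about $K$, one can ask how rough $K$ may be if $K_t$ is to be smooth for $t>0$. Lauer~\cite{Lauer1} showed that it is enough for $K$ to be connected and locally-connected. Lam and Lauer~\cite{LL} then showed that local connectedness is not necessary, by proving that the topologist's sine curve, closed up by an arc, becomes a smooth closed curve. In this paper we show that no hypothesis is needed at all.

Throughout, a \emph{curve} is a smooth embedded closed curve, and a \emph{smooth domain} is a compact connected region bounded by finitely many disjoint curves. We write $m$ for Lebesgue measure, $\len$ for length and $\kappa$ for curvature. The regularity of a curve $\gamma$ enclosing area $a$ is measured by the scale-invariant quantities
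$$
\|\gamma\|_j=a^{-1/2}\len(\gamma)+\sum_{i=0}^j a^{(i+1)/2}\max_\gamma|\partial_s^i\kappa|,\qquad j\geq0.
$$
Our main result is the following:

\begin{theorem}\label{main}
Let $K\subset\R^2$ be compact and let $t>0$.
\begin{enumerate}
\item The components of $K_t$ are the nonempty sets $X_t$, where $X$ is a component of $K$.
\item Each of them is a curve, a smooth domain or a point, and only finitely many are points.
\item The curves making up $\partial K_t$ move by curve shortening flow. For all $t_0>0$ and $j\geq 0$ there is a constant $C=C(K,t_0,j)$ such that each of these curves $\Gamma$ satisfies $\|\Gamma\|_j\leq C$ whenever $t\geq t_0$.
\end{enumerate}
\end{theorem}

There may be infinitely many curves, as for a Cantor set of concentric circles. For each single component the topology of the evolution is determined by areas alone:

\begin{theorem}\label{connected}
Let $K\subset\R^2$ be compact and connected, let $U^1,U^2,\ldots$ be the bounded components of $\R^2\setminus K$, if any, and set $T=\frac1{2\pi}\big(m(K)+\sum_i m(U^i)\big)$. Then $K_t=\emptyset$ for $t>T$, and $K_T$ is a point if $T>0$. For $0<t<T$:
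\begin{enumerate}
\item if $m(K)=0$ and there is exactly one $U^i$, then $K_t$ is a curve;
\item otherwise $K_t$ is a smooth domain with exactly $1+\#\{i\mid m(U^i)>2\pi t\}$ boundary curves.
\end{enumerate}
\end{theorem}

In particular, a compact set fattens (develops interior) if and only if one of its components has positive area or at least two bounded complementary components. The first case of Theorem~\ref{connected} contains the theorem of~\cite{LL}, and it applies equally to a pseudo-circle of measure zero. A pseudo-arc of measure zero vanishes at once, while a common boundary of three bounded Lakes of Wada becomes a smooth domain. Compactness cannot be dropped; see Section~\ref{sec_examples}.

Earlier results on rough initial data include those of Ecker and Huisken~\cite{EH} for locally Lipschitz hypersurfaces, Hershkovits~\cite{Hersh} for Reifenberg sets, and Lauer~\cite{Lauer2} for Jordan curves on the sphere. The proofs in~\cite{Lauer1} and~\cite{LL} bound the length of smooth approximations by counting their intersections with suitable foliations. This requires some control on how the approximations oscillate, which is supplied by local connectedness in~\cite{Lauer1} and by the explicit shape of the set in~\cite{LL}. Here we use only area.


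\subsection{Overview}

As in~\cite{Lauer1,LL}, we approximate by monotone sequences of curves. However wild such a sequence is, its enclosed areas converge, so all its late terms are close to one fixed term in the following sense.

\begin{defn}
Two curves are \emph{$A$-close} if they are disjoint and bound an annulus of area at most $A$.
\end{defn}

Let $\gamma_t$ denote the curve shortening flow of a curve $\gamma$, and let $T_\gamma$ be its extinction time. The main step is a length estimate.

\begin{theorem}\label{length}
Let $\sigma$ be a curve and suppose that $0<A/\pi<t_1<T_\sigma$. There is a constant $C=C(\sigma,A,t_1)$ such that $\len(\gamma_{t_1})\leq C$ for every curve $\gamma$ that is $A$-close to $\sigma$ and has $T_\gamma>t_1$.
\end{theorem}

A compactness argument then converts length into curvature:

\begin{theorem}\label{delayed}
Let $\sigma$ be a curve and suppose that $0<A/\pi<t_0<T_\sigma$. For each $j$ there is a constant $C=C(\sigma,A,t_0,j)$ such that every curve $\gamma$ that is $A$-close to $\sigma$ satisfies
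$$
\|\gamma_t\|_j\leq C\qquad\text{for } t_0\leq t<T_\gamma.
$$
\end{theorem}

Both theorems fail before time $A/\pi$, even when $\sigma$ is a circle (Section~\ref{sec_examples}). The idea that one curve should control another from time $A/\pi$ onwards is due to Sobnack and Topping~\cite{ST1}. They proposed it for compact as well as noncompact curves, proved it for graphs lying over a line, and showed that the threshold is sharp in that setting. Further noncompact cases appear in~\cite{S,ST3}, and a monotonicity property of nested closed curves in~\cite{ST2}. Theorem~\ref{delayed} is the version for closed curves, with constants depending on the initial reference curve.

In our application $A$ is as small as we please, so the delay disappears and the approximations converge smoothly at every positive time. The same argument solves the Cauchy problem for the boundary of any simply-connected domain of finite area, bounded or not (Corollary~\ref{cauchy}).


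\subsection{The proof of Theorem~\ref{length}}

Let $W_t$ be the side of $\gamma_t$ that contains $\sigma_t$. We compare the area of a set $E\subset W_t$ with the length $P(E)$ of the part of its boundary that lies in $W_t$. Initially $\gamma$ may have many thin fingers, and all we know is that $m(E)\leq A+\Lambda P(E)^2$. A maximum principle shows that the additive error $A$ can be decreased at any rate less than $\pi$. Once it is gone, the coefficient of $P(E)^2$ can be lowered in arbitrarily short time to its half-plane value $1/2\pi$, at the cost of a cubic term. The resulting inequality forces $W_t$ to contain a disk of definite radius at each boundary point, and this bounds the length.

Isoperimetric comparison for curve shortening flow was introduced by Hamilton~\cite{Ham} and developed by Andrews and Bryan~\cite{AB}, who deduced curvature bounds from it. The variational computation in Lemma~\ref{propagate} and the expansion in Lemma~\ref{disks} follow their method. The new point is that our comparison function gives no initial information about sets of area less than $A$. It corresponds to a profile that is not concave, and the extremal sets may be disconnected.


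\subsection{Organization of Paper}

Section~\ref{sec_lsf} describes level-set flow in terms of smooth approximations. Section~\ref{sec_iso} contains the isoperimetric inequality, from which Theorem~\ref{length} is deduced in Section~\ref{sec_length}. In Section~\ref{sec_curv} we prove Theorem~\ref{delayed}, and in Section~\ref{sec_proof} we prove Theorems~\ref{connected} and~\ref{main}. Section~\ref{sec_examples} gives two examples that show the results are sharp.


\section{Level-set flow and approximating sequences}\label{sec_lsf}

By Gage-Hamilton~\cite{GH} and Grayson~\cite{Gr}, a curve $\gamma$ remains embedded under curve shortening flow, eventually becomes strictly convex, and shrinks to a point at time $T_\gamma$. It encloses area $2\pi(T_\gamma-t)$ at time $t$ and stays in its initial convex hull. On compact subintervals of $[0,T_\gamma)$ the flow depends continuously on $\gamma$ in the smooth topology. Disjoint curves remain disjoint, so $A$-close curves remain $A$-close while both exist.

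By a \emph{smooth disk} we mean the closed region $D$ bounded by a curve $\gamma$. We let $D_t$ be the closed region bounded by $\gamma_t$ for $t<T_\gamma$, the extinction point for $t=T_\gamma$, and the empty set afterwards. We use Ilmanen's formulation~\cite{I} of level-set flow.

\begin{defn}[Level-set flow]\label{lsf}
A family $\{Z_t\}_{t\geq0}$ of compact sets with closed space-time track is a \emph{weak-set flow} if, whenever a curve $\gamma$ is disjoint from $Z_s$, the curve $\gamma_t$ is disjoint from $Z_{s+t}$ for $0\leq t<T_\gamma$. The \emph{level-set flow} $K_t$ of a compact set $K$ is the largest weak-set flow starting from $K$.
\end{defn}

We need two standard properties~\cite{ES,I,Lauer1}. First, $K\subset K'$ implies $K_t\subset K'_t$. Second, level-set flow is classical on smooth data: a smooth domain $D\setminus\bigcup_i\inter D^i$, where the $D^i\subset\inter D$ are disjoint smooth disks, evolves to $D_t\setminus\bigcup_i\inter D^i_t$, and a finite disjoint union of smooth domains evolves to the disjoint union of their flows.

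\begin{lemma}\label{decreasing}
If $K^1\supset K^2\supset\cdots$ are compact sets with intersection $K$, then $K_t=\bigcap_nK^n_t$.
\end{lemma}

\begin{proof}
Monotonicity gives $K_t\subset\bigcap_nK^n_t$. A curve disjoint from $\bigcap_nK^n_s$ is disjoint from some $K^n_s$, by compactness. Hence $\bigcap_nK^n_t$ is a weak-set flow, which gives the other inclusion.
\end{proof}


\subsection{Approximations}

Call a compact connected set \emph{full} if its complement is connected. The Riemann mapping theorem provides the following sequences.

\begin{defn}[Allowable approximations]\label{approx}
For a simply-connected domain $U$ of finite area, an \emph{allowable approximation} is a sequence of smooth disks with $D^n\subset\inter D^{n+1}$ and $\bigcup_nD^n=U$. For a full set $H$, it is a sequence of smooth disks with $D^{n+1}\subset\inter D^n$ and $\bigcap_nD^n=H$.
\end{defn}

In the second case $H_t=\bigcap_nD^n_t$ by Lemma~\ref{decreasing}. In the first case we define $U_t=\bigcup_n\inter D^n_t$. This does not depend on the approximation, since every disk of one approximation lies in some disk of any other.

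If $K$ is compact and connected, the bounded components $U^i$ of its complement are simply-connected, and $\hat K=K\cup\bigcup_iU^i$ is full.

\begin{lemma}\label{formula}
If $K$ is compact and connected, then $K_t=\hat K_t\setminus\bigcup_iU^i_t$. The sets $U^i_t$ are pairwise disjoint subsets of $\hat K_t$.
\end{lemma}

\begin{proof}
Let $D^n$ and $D^{i,n}$ be allowable approximations of $\hat K$ and $U^i$. The smooth domains $D^n\setminus\bigcup_{i\leq n}\inter D^{i,n}$ decrease to $K$, so the formula follows from Lemma~\ref{decreasing}. The last assertion follows from the avoidance principle.
\end{proof}


\section{The area of a set with small perimeter}\label{sec_iso}

In this section and the next, $\sigma$, $A$, $t_1$ and $\gamma$ are as in Theorem~\ref{length}, and $0\leq t\leq t_1$. Let $W_t$ be the component of $\R^2\setminus\gamma_t$ containing $\sigma_t$, and let $V_t$ be the component of $\R^2\setminus\sigma_t$ not containing $\gamma_t$. Then
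$$
V_t\subset W_t,\qquad m(W_t\setminus V_t)\leq A.
$$
Both sets are bounded if $\gamma$ lies outside $\sigma$, and both are unbounded otherwise. We choose the sign of $\kappa$ so that $\gamma_t$ has velocity $\kappa N$, where $N$ is the unit normal pointing into $W_t$. The perimeter of a set $E$ in an open set $O$ is denoted by $P(E;O)$, and $P(E)$ means $P(E;W_t)$.

There is a constant $\Lambda=\Lambda(\sigma,t_1)\geq1$ such that
\begin{equation}\label{reliso}
\min\{m(F),m(V_t\setminus F)\}\leq\Lambda P(F;V_t)^2
\end{equation}
for every $F\subset V_t$ of finite area. Indeed, this is the relative isoperimetric inequality for the unit disk or its exterior, and the sets $V_t$ are uniformly bi-Lipschitz diffeomorphic to one of these. Set
$$
v=\pi(T_\sigma-t_1),\qquad p_0=\min\Big\{1,\sqrt{v/2\Lambda}\Big\},\qquad c_0=\frac{A+v}{p_0^3}.
$$
None of these constants depends on $\gamma$.

\begin{defn}
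A set $E\subset W_t$ of finite perimeter is \emph{admissible} at time $t$ if $m(E\cap V_t)\leq v$.
\end{defn}

Since $m(V_t)\geq2v$, inequality~(\ref{reliso}) shows that every admissible set satisfies
\begin{equation}\label{apriori}
m(E\cap V_t)\leq\Lambda P(E)^2,\qquad m(E)\leq A+\Lambda P(E)^2,\qquad m(E)\leq A+v.
\end{equation}

Suppose that $\alpha$ is a round circle in $W_t$, or a smooth crosscut of $W_t$, and that $\len(\alpha)<p_0$. Then $\alpha$ divides $W_t$ into two pieces, and one of them, which we call $Q_\alpha$, is bounded and satisfies
\begin{equation}\label{cut}
m(Q_\alpha\cap V_t)\leq\Lambda\len(\alpha)^2<v/2.
\end{equation}
For a circle, $Q_\alpha$ is the part of $W_t$ inside it. For a crosscut, apply~(\ref{reliso}) to a bounded piece; in this case $Q_\alpha$ is a Jordan domain bounded by $\alpha$ and a subarc of $\gamma_t$.

The goal of this section is the following inequality.

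\begin{theorem}\label{iso}
There is a constant $c_1=c_1(\sigma,A,t_1)>0$ such that every set $E$ that is admissible at time $t_1$ satisfies
$$
m(E)\leq\frac1{2\pi}P(E)^2+c_1P(E)^3.
$$
\end{theorem}

It follows from two applications of a maximum principle:

\begin{lemma}\label{propagate}
Let $b\geq0$, $\beta\geq1/2\pi$ and $c\geq c_0$ be $C^1$ functions on $[t',t'']\subset[0,t_1]$. Suppose that
$\Phi(p,t)=b(t)+\beta(t)p^2+c(t)p^3$ satisfies
\begin{equation}\label{super}
\partial_t\Phi(p,t)\geq\frac1{2\beta(t)}-\pi\qquad\text{for all } p\geq0,\ t\in[t',t''].
\end{equation}
If $m(E)\leq\Phi(P(E),t)$ holds for all admissible sets at time $t=t'$, then it holds for all admissible sets at time $t=t''$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{iso}]
Let $t_*=\frac12(A/\pi+t_1)$ and $\tau=t_1-t_*$. Since $A/t_*<\pi$, we can choose $\beta_0\geq\Lambda$ with $1/(2\beta_0)\leq\pi-A/t_*$. On $[0,t_*]$ the function
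$$
\Phi(p,t)=A(1-t/t_*)+\beta_0p^2+c_0p^3
$$
satisfies~(\ref{super}), and the inequality at $t=0$ is given by~(\ref{apriori}). Hence $m(E)\leq\beta_0P(E)^2+c_0P(E)^3$ at time $t_*$.

Now put $B=\beta_0-1/2\pi$, $q=(\beta_0/\tau)^{3/2}$ and $\theta=(t_1-t)/\tau$. On $[t_*,t_1]$ take
$$
b=0,\qquad \beta=\frac1{2\pi}+B\theta^2,\qquad c=c_0+q(t-t_*).
$$
Minimizing in $p$, and using $\theta\leq1$, $B\leq\beta_0$ and $\beta\leq\beta_0$, we find
$$
\partial_t\Phi=qp^3-\frac{2B\theta}{\tau}p^2\geq-\frac4{27q^2}\Big(\frac{2B\theta}{\tau}\Big)^3=-\frac{32}{27}\Big(\frac{B\theta}{\beta_0}\Big)^3\geq-\frac{\pi B\theta^2}{\beta}=\frac1{2\beta}-\pi.
$$
So Lemma~\ref{propagate} applies again, and the theorem holds with $c_1=c_0+q\tau$.
\end{proof}

The proof of Lemma~\ref{propagate} uses the regularity theory for the partitioning problem (\cite{GMT} in the interior and~\cite{Gru} at the boundary; see also~\cite{SZ}), in the following form. Let $W$ be a planar domain with smooth compact boundary, and let $E\subset W$ have finite area and finite positive perimeter in $W$. Suppose that $E$ minimizes $P(\cdot\,;W)$ among all sets of the same area that differ from $E$ in sufficiently small measure. Then, after a change on a null set, $E$ is open and the closure of $W\cap\partial E$ is a smooth embedded $1$-manifold. Its boundary is its intersection with $\partial W$, it meets $\partial W$ orthogonally, and its signed curvature is a constant $\lambda$. Having finite length, it consists of finitely many circles and crosscuts.

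\begin{proof}[Proof of Lemma~\ref{propagate}]
Suppose the conclusion fails. Then for some $\eta>0$ the functional
$$
J(E,t)=m(E)-\Phi(P(E),t)-\eta(t-t')
$$
has a positive supremum $M$ over all $t\in[t',t'']$ and all $E$ admissible at time $t$. If $J(E,t)>0$, then $c_0P(E)^3<A+v$, and so by~(\ref{apriori})
\begin{equation}\label{slack}
P(E)<p_0,\qquad m(E\cap V_t)<v/2.
\end{equation}
We will also use the inequality
\begin{equation}\label{superadd}
\Phi(p+\ell,t)\geq\Phi(p,t)+\frac{\ell^2}{2\pi}\qquad (p,\ell\geq0).
\end{equation}

\emph{Step 1: The supremum is attained.} Take a maximizing sequence $(E_i,s_i)$. By~(\ref{slack}) and compactness in $BV$ we may assume that $s_i\to t$, that $E_i\to E$ in $L^1_{loc}(\R^2)$ with $E$ admissible at time $t$, that $P(E_i)\to p$, and that $m(E_i)\to m(E)+\mu$ with $\mu\geq0$. We claim that
\begin{equation}\label{lsc}
p\geq P(E)+\sqrt{4\pi\mu}.
\end{equation}
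If $W_t$ is bounded, then $\mu=0$ and this is lower semicontinuity of perimeter. Otherwise let $B_R$ be a large round disk centered at the origin. Choose $r_i\in(R,2R)$ such that $E_i\cap\partial B_{r_i}$ has length at most $(A+v)/R$. The isoperimetric inequality for $E_i\setminus B_{r_i}$ gives
$$
P(E_i)\geq P(E_i;W_{s_i}\cap B_R)+\sqrt{4\pi\,m(E_i\setminus B_{2R})}-\frac{A+v}{R}.
$$
Letting $i\to\infty$ and then $R\to\infty$ proves~(\ref{lsc}). Together with~(\ref{superadd}) it gives $J(E,t)\geq M+\mu$. Thus $(E,t)$ is a maximizer. By hypothesis $t>t'$. Also $P(E)>0$, because $W_t$ is connected and both $E$ and $W_t\setminus E$ have positive area.

\emph{Step 2: The shape of $E$.} By~(\ref{slack}), every set of finite perimeter that is close to $E$ in measure is admissible. Since $\Phi$ is strictly increasing in $p$, the regularity theorem applies to $E$. Let $\alpha$ be a component of $W_t\cap\partial E$. The set $E\cup Q_\alpha$ is admissible by~(\ref{cut}) and~(\ref{slack}), and its perimeter is at most $P(E)$. Maximality therefore forces $m(Q_\alpha\setminus E)=0$, so $Q_\alpha$ is a component of $E$.

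If $\alpha$ were a circle of length $\ell$, removing $Q_\alpha$ from $E$ would lower the area by at most $\ell^2/4\pi$ and lower $\Phi$ by at least $\ell^2/2\pi$, contradicting maximality. Hence $E$ is the disjoint union of $k\geq1$ Jordan domains, each bounded by a subarc of $\gamma_t$ and a crosscut that meet at right angles. Take $\lambda$ to be positive when $E$ is convex along the crosscuts, and write $P=P(E)$. The Gauss-Bonnet theorem gives
\begin{equation}\label{GB}
\int_{\gamma_t\cap\partial E}\kappa\,ds=k\pi-\lambda P.
\end{equation}
Let $S$ be the sum of the values of $\kappa$ at the $2k$ endpoints of the crosscuts.

\emph{Step 3: Variation in space.} Move each crosscut outwards from $E$ to the parallel arc at signed distance $r$, extending or trimming it so that it still ends on $\gamma_t$. Let $a(r)$ and $P(r)$ be the area and perimeter of the resulting admissible set. In Fermi coordinates $(u,r)$ about a crosscut the metric is $(1+\lambda r)^2du^2+dr^2$, and the parallel arc is given by $u_-(r)\leq u\leq u_+(r)$. The lines $u=u_\pm(0)$ are straight and tangent to $\gamma_t$ at the endpoints, so $u_\pm'(0)=0$ and $u_\pm''(0)=\mp\kappa$. Since $a'(r)=P(r)=\sum(1+\lambda r)(u_+-u_-)$, we obtain
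$$
a'(0)=P,\qquad a''(0)=P'(0)=\lambda P,\qquad P''(0)=-S.
$$
The function $a(r)-\Phi(P(r),t)$ has a maximum at $r=0$. Its first derivative gives $\lambda=1/\Phi_p$, and its second derivative then gives
\begin{equation}\label{second}
\lambda P+\Phi_pS\leq\frac{P^2\Phi_{pp}}{\Phi_p^2}=\frac{2\beta+6cP}{(2\beta+3cP)^2}\leq\frac1{2\beta}.
\end{equation}

\emph{Step 4: Variation in time.} Now keep the circles containing the crosscuts fixed and let $\gamma_t$ move, again extending or trimming the crosscuts. This gives admissible sets at all slightly earlier times. At time $t$ their perimeter has derivative $-S$, and by~(\ref{GB}) their area has derivative $\lambda P-k\pi$. Since $J$ is maximal at time $t>t'$, inequalities~(\ref{second}) and~(\ref{super}) yield
$$
0\leq\lambda P-k\pi+\Phi_pS-\partial_t\Phi-\eta\leq\frac1{2\beta}-\pi-\partial_t\Phi-\eta\leq-\eta,
$$
a contradiction.
\end{proof}


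\section{Proof of Theorem~\ref{length}}\label{sec_length}

Write $W=W_{t_1}$ and $\Gamma=\gamma_{t_1}$. For $x\in\Gamma$ let $\Delta_r(x)$ be the open disk of radius $r$ centered at $x+rN(x)$. Set
$$
\rho_0=\min\Big\{\frac{p_0}2,\frac1{50c_1}\Big\}.
$$

\begin{lemma}\label{disks}
$\Delta_{\rho_0}(x)\subset W$ for every $x\in\Gamma$.
\end{lemma}

\begin{proof}
We first bound $\kappa$ from above. For small $r$ the set $E=W\cap B_r(x)$ is admissible, and
$$
P(E)=\pi r-\kappa(x)r^2+O(r^3),\qquad m(E)=\frac\pi2r^2-\frac{\kappa(x)}3r^3+O(r^4).
$$
Thus $m(E)-P(E)^2/2\pi=\frac23\kappa(x)r^3+O(r^4)$, and Theorem~\ref{iso} gives $\kappa\leq\frac32\pi^3c_1<47c_1$.

Let $\rho>0$ be the supremum of those $r$ for which $\Delta_r(x)\subset W$ for all $x$, and suppose that $\rho<\rho_0$. Then $\rho\kappa<1$ on $\Gamma$. Choose $r_i\downarrow\rho$ and points $x_i,y_i\in\Gamma$ with $y_i\in\Delta_{r_i}(x_i)$. Because $\rho\kappa<1$, the points $x_i$ and $y_i$ stay a definite distance apart along $\Gamma$. In the limit we obtain a disk in $W$, of radius $\rho$ and with center $z$, that touches $\Gamma$ at two distinct points $x$ and $y$.

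These points are antipodal. To see this, consider the distance functions to short subarcs of $\Gamma$ around $x$ and around $y$. They are smooth near $z$ because $\rho\kappa<1$. If $x$ and $y$ were not antipodal, their gradients at $z$ would be linearly independent, so at some nearby point both would equal the same number $r<\rho$. The corresponding foot points $x'\neq y'$ would satisfy $y'\in\partial\Delta_r(x')$. Hence $y'\in\Delta_\rho(x')\subset W$, which is impossible.

The diameter $\alpha$ from $x$ to $y$ is therefore a crosscut of length $2\rho<p_0$. The set $Q_\alpha$ is admissible by~(\ref{cut}) and contains half of the disk, so Theorem~\ref{iso} gives
$$
\frac\pi2\rho^2\leq\frac2\pi\rho^2+8c_1\rho^3.
$$
This implies $\rho>1/(9c_1)>\rho_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{length}]
By Lemma~\ref{disks}, $x$ is the unique point of $\Gamma$ nearest to $x+rN(x)$ when $0<r<\rho_0$. So the map $(x,r)\mapsto x+rN(x)$ is injective on $\Gamma\times(0,\rho_0)$. Its Jacobian is $1-r\kappa\geq1-r/\rho_0$, and hence its image is a subset of $W$ of area at least $\frac12\rho_0\len(\Gamma)$.

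If $\gamma$ lies outside $\sigma$, then $m(W)\leq2\pi T_\sigma+A$. If $\gamma$ lies inside $\sigma$, the image lies in the $1$-neighbourhood of the convex hull of $\sigma$. In either case $\len(\Gamma)$ is bounded in terms of $\sigma$, $A$ and $t_1$.
\end{proof}


\section{Bounded curvature at positive times}\label{sec_curv}

We now show that for embedded curves a length bound implies all higher estimates at later times. The first part of the argument is the familiar smoothing of curves with square-integrable curvature; compare~\cite{Ang}.

\begin{lemma}\label{compact}
Let $\gamma^n$ be curves in a fixed bounded set with $\len(\gamma^n)\leq L$ and $T_{\gamma^n}\to T>0$. Then a subsequence of the flows $\gamma^n_t$ converges smoothly, on compact subintervals of $(0,T)$, to a curve shortening flow of embedded curves with extinction time $T$.
\end{lemma}

\begin{proof}
Fix $0<\tau<T/4$ and take $n$ large. Let $y=\int\kappa^2ds$ and $z=\int\kappa_s^2ds$ along $\gamma^n_t$. Since $\frac d{dt}\len=-y$, there is a time $s_n\in(0,\tau)$ at which $y\leq Y:=L/\tau$. From $4\pi^2\leq y\len$ we get
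\begin{equation}\label{sup}
\max\kappa^2\leq\frac y{\len}+2\sqrt{yz}\leq y^2+2\sqrt{yz}.
\end{equation}
The equation $\kappa_t=\kappa_{ss}+\kappa^3$ then gives
$$
y'=-2z+\int\kappa^4ds\leq-2z+y^3+2y^{3/2}z^{1/2}\leq2y^3-z.
$$
Let $\delta=\min\{\tau,1/(16Y^2)\}$. On $[s_n,s_n+\delta]$ we have $y\leq2Y$ and $\int z\,dt\leq2Y$. By~(\ref{sup}), at some time in this interval the curvature is bounded independently of $n$. By the maximum principle it stays bounded for a further definite time, and the standard interior estimates bound its derivatives. After passing to a subsequence, the flows therefore converge smoothly on a fixed open interval $I\subset(0,3\tau)$. The limit is a flow $\Gamma_t$ of immersed closed curves with rotation index $\pm1$.

We claim that $\Gamma_t$ is embedded for $t\in I$. Parametrize it by arclength, and suppose that $\Gamma_t(u)=\Gamma_t(w)$ for distinct parameters $u$ and $w$. Since the $\gamma^n_t$ are embedded, the two branches are tangent, and in a space-time neighbourhood they are ordered graphs over the common tangent line. By the strong maximum principle they coincide near the point of contact. Thus
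$$
\Gamma_t(u+s)=\Gamma_t(w+\epsilon s)
$$
for small $s$, where $\epsilon=\pm1$. By the same reasoning the identity persists as long as the two parameters are distinct. If $\epsilon=-1$ the parameters eventually meet, and at that point $\Gamma_t'=-\Gamma_t'$, which is impossible. If $\epsilon=1$ then $\Gamma_t$ is a multiple cover of a closed immersed curve, which is impossible for rotation index $\pm1$. This proves the claim.

For $t\in I$ the curve $\Gamma_t$ encloses area $2\pi(T-t)$, so the limit flow extends to time $T$. By continuous dependence the convergence holds on compact subintervals of $[3\tau,T)$. Let $\tau\to0$ and take a diagonal subsequence.
\end{proof}

\begin{lemma}\label{uniform}
Given $L,\tau>0$ and $j\geq0$ there is a constant $C$ such that every curve $\gamma$ with $\len(\gamma)\leq L$ satisfies $\|\gamma_t\|_j\leq C$ for $\tau\leq t<T_\gamma$.
\end{lemma}

\begin{proof}
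Otherwise there are curves $\gamma^n$ of length at most $L$, with extinction times $T_n$, and times $s_n\in[\tau,T_n)$ such that $\|\gamma^n_{s_n}\|_j\to\infty$. The $T_n$ are bounded by the isoperimetric inequality. After translating and passing to a subsequence, $T_n\to T\geq\tau$ and the flows converge as in Lemma~\ref{compact}. This forces $s_n\to T$.

The limit flow is strictly convex at some time $t'<T$, and hence so is $\gamma^n_{t'}$ for large $n$. For convex curves the ratio of squared length to area does not increase under the flow~\cite{Gage}. Thus $\len(\gamma^n_t)^2\leq C'(T_n-t)$ for $t\geq t'$, with $C'$ independent of $n$. The rescaled curves
$$
\tilde\gamma^n=(T_n-s_n)^{-1/2}\,\gamma^n_{2s_n-T_n}
$$
therefore have bounded length and extinction time $2$. After translating them, Lemma~\ref{compact} shows that $\|\tilde\gamma^n_1\|_j=\|\gamma^n_{s_n}\|_j$ is bounded along a subsequence, a contradiction.
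\end{proof}

\begin{proof}[Proof of Theorem~\ref{delayed}]
We may assume that $T_\gamma>t_0$. Choose $t_1\in(A/\pi,t_0)$. Theorem~\ref{length} bounds $\len(\gamma_{t_1})$, and we apply Lemma~\ref{uniform} to $\gamma_{t_1}$ with $\tau=t_0-t_1$.
\end{proof}

One consequence is that disjointness alone makes a bounded family of curves uniformly regular.

\begin{corollary}\label{family}
Let $\mathcal G$ be any family of pairwise disjoint curves in a bounded subset of $\R^2$. For all $t_0>0$ and $j\geq0$ there is a constant $C$ such that $\|\gamma_t\|_j\leq C$ for every $\gamma\in\mathcal G$ and $t_0\leq t<T_\gamma$.
\end{corollary}

\begin{proof}
Discard the curves with $T_\gamma\leq t_0$ and put $A=\pi t_0/2$. Consider a subfamily in which no two curves are $A$-close. Those members whose enclosed areas lie in one interval $[kA,(k+1)A)$ are not nested, so they bound disjoint disks of area greater than $2\pi t_0$. These disks lie in a fixed ball, and only finitely many $k$ occur. The size of such a subfamily is therefore bounded, and we can choose a maximal one, $\mathcal S$.

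Every curve of $\mathcal G\setminus\mathcal S$ is $A$-close to some $\sigma\in\mathcal S$, and Theorem~\ref{delayed} applies to it. Lemma~\ref{uniform} applies to the finitely many curves of $\mathcal S$.
\end{proof}


\section{Proof of Theorem~\ref{main}}\label{sec_proof}

We begin with the two kinds of sets that appear in Lemma~\ref{formula}.

\begin{lemma}\label{pieces}
Let $Z$ be a simply-connected domain of finite area or a full set, and let $T=m(Z)/2\pi$.
\begin{enumerate}
\item For $0<t<T$ the sets $\partial Z_t$ are curves moving by curve shortening flow, with extinction time $T$. The set $Z_t$ is the open region that they bound if $Z$ is a domain, and the closed region if $Z$ is full.
\item $Z_t=\emptyset$ for $t>T$. If $T>0$, then $Z_T$ is empty when $Z$ is a domain and is a point when $Z$ is full.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D^n$ be an allowable approximation and $\gamma^n=\partial D^n$. Then $T_{\gamma^n}\to T$ monotonically. Fix $t_1\in(0,T)$ and put $A=\pi t_1/2$. Choose $n_0$ so large that $T_{\gamma^n}>t_1$ and $|m(D^n)-m(Z)|\leq A$ for all $n\geq n_0$. For $n>n_0$ the curve $\gamma^n$ is $A$-close to $\sigma=\gamma^{n_0}$. By Theorem~\ref{length} the curves $\gamma^n_{t_1}$ have uniformly bounded length. Since they are nested, they lie in a bounded set.

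By Lemma~\ref{compact}, a subsequence converges smoothly on $(t_1,T)$ to an embedded flow $\Gamma_t$ with extinction time $T$. The disks $D^n_t$ are monotone in $n$. So in the increasing case the union of their interiors is the open region bounded by $\Gamma_t$, and in the decreasing case their intersection is the closed region. As $t_1$ is arbitrary, this proves the first statement.

If $t>T$ then $D^n_t=\emptyset$ for large $n$, and in the increasing case this holds for $t=T$ as well. In the decreasing case with $T>0$, the set $Z_T$ is a decreasing intersection of nonempty compact sets, so it is nonempty. For each $t\in(0,T)$ we have $D^n_T\subset\mathrm{conv}\,D^n_t$, and hence $Z_T\subset\mathrm{conv}\,\Gamma_t$. Since $\Gamma_t$ shrinks to a point, $Z_T$ is that point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connected}]
Note that $T=m(\hat K)/2\pi$. The assertions for $t\geq T$ follow directly from Lemmas~\ref{formula} and~\ref{pieces}.

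Let $0<t<T$. By the same lemmas, $K_t$ is obtained from the smooth disk $\hat K_t$ by removing disjoint open disks $U^i_t$, one for each of the finitely many $i$ with $m(U^i)>2\pi t$. The boundary curves of all these disks move by curve shortening flow and never cross. By the strong maximum principle, any two of them are disjoint or equal at time $t$.

Two curves $\partial U^i_t$ cannot be equal, since they bound disjoint disks. The curves $\partial U^i_t$ and $\partial\hat K_t$ are nested, so they are equal exactly when $m(U^i)=m(\hat K)$. This happens exactly when $m(K)=0$ and $U^i$ is the only bounded complementary component, and then $K_t=\partial\hat K_t$. In every other case all the curves are disjoint and $K_t$ is a smooth domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose compact sets $K^1\supset K^2\supset\cdots$ with intersection $K$, each a finite disjoint union of smooth domains. For a component $X$ of $K$, let $X^n$ be the component of $K^n$ containing $X$. Then $\bigcap_nX^n$ is a connected subset of $K$ containing $X$, so it equals $X$. By Lemma~\ref{decreasing}, $X_t=\bigcap_nX^n_t\subset K_t$.

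Conversely, let $x\in K_t$. For each $n$ there is a unique component $Y^n$ of $K^n$ with $x\in Y^n_t$. By monotonicity and uniqueness, $Y^{n+1}\subset Y^n$. Thus $\bigcap_nY^n$ is a nonempty connected subset of $K$. If $X$ is the component containing it, then $Y^n=X^n$ for all $n$, and so $x\in X_t$.

If $X\neq Y$ are components of $K$, then $X^n\neq Y^n$ for large $n$, so $X_t$ and $Y_t$ lie in different components of $K^n_t$. Each nonempty $X_t$ is connected by Theorem~\ref{connected}. This proves (1).

By Theorem~\ref{connected}, each nonempty $X_t$ is a curve, a smooth domain or a point, and it is a point exactly when $m(\hat X)=2\pi t$. For distinct components $X$ and $Y$, either $\hat X\cap\hat Y=\emptyset$, or one of $\hat X,\hat Y$ lies in the interior of the other and has strictly smaller area. The sets $\hat X$ of area $2\pi t$ are therefore disjoint. They lie in the convex hull of $K$, so there are finitely many. This proves (2).

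The boundary of $K_t$ is the union of the boundaries of its components. Let $\mathcal G$ be the family of boundary curves of the components of $K_{t_0/2}$. These are pairwise disjoint and lie in a bounded set. By Lemmas~\ref{formula} and~\ref{pieces}, for $t\geq t_0$ each curve in $\partial K_t$ is the evolution of a member of $\mathcal G$ for time $t-t_0/2$. Statement (3) now follows from Corollary~\ref{family}.
\end{proof}

\begin{remark}
Let $u$ be the viscosity solution of the level-set equation with continuous, compactly supported initial data. The level sets $\{u(\cdot,t)=c\}$ with $c\neq0$ are pairwise disjoint level-set flows. Applying Corollary~\ref{family} to all their boundary curves at once shows that the constant in Theorem~\ref{main} can be taken independent of $c$.
\end{remark}

\begin{corollary}\label{cauchy}
Let $U$ be a simply-connected domain of finite area. There is exactly one curve shortening flow $\Gamma_t$ of embedded closed curves, defined for $0<t<m(U)/2\pi$, such that $\Gamma_t$ encloses area $m(U)-2\pi t$ and each compact subset of $U$ is enclosed by $\Gamma_t$ for all sufficiently small $t$.
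\end{corollary}

\begin{proof}
The flow $\partial U_t$ has these properties by Lemma~\ref{pieces}. Let $\Gamma_t$ be any such flow, and let $D^n$ be an allowable approximation of $U$. For small $s$ the curve $\Gamma_s$ encloses $D^n$, so $\Gamma_{s+t}$ encloses $D^n_t$. Letting $s\to0$ and then $n\to\infty$ shows that $U_t$ lies in the region bounded by $\Gamma_t$. The two regions have the same area, so $\Gamma_t=\partial U_t$.
\end{proof}


\section{Two examples}\label{sec_examples}

Both examples use the grim reaper, which translates with speed $\pi/w$ when its width is $w$.

\subsection{The threshold $A/\pi$ is optimal}

This is a compact version of the thin spikes of~\cite{ST1}. Let $\sigma$ be a circle centered at the origin and suppose that $0<t<A/\pi<T_\sigma$. Fix $A'\in(\pi t,A)$. For small $w$, let $g_s$ be the part in $\{x\geq0\}$ of the grim reaper that lies in the strip $|y|<w/2$, opens to the left, and has its tip at $((A'-\pi s)/w,0)$ at time $s$.

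The region between $g_0$ and the $y$-axis has area less than $A'$. Hence there is a curve $\gamma^w$ that is $A$-close to $\sigma$ and encloses both $\sigma$ and $g_0$. If $w$ is small, then for $0\leq s\leq t$ the endpoints of $g_s$ lie inside $\sigma_s$, and therefore inside $\gamma^w_s$. By the maximum principle the whole arc $g_s$ stays inside $\gamma^w_s$. It follows that
$$
\len(\gamma^w_t)\geq\frac{A'-\pi t}{w}\to\infty\qquad\text{as } w\to0.
$$
So neither Theorem~\ref{length} nor Theorem~\ref{delayed} holds at any time before $A/\pi$.

\subsection{Compactness is necessary}

Definition~\ref{lsf} makes sense for closed sets, but Theorem~\ref{main} is false for them, even if they are connected. For $n\geq1$ let $a_n=2^{-n}$ and $k_n=2^{n+3}$, and consider the regions
$$
G^n_t=\Big\{(x,y)\ \Big|\ |x-a_n|<\frac{\pi}{2k_n},\quad \cos k_n(x-a_n)>e^{k_n^2(t-1)-k_ny}\Big\}.
$$
They are bounded by grim reapers that move upwards in disjoint vertical strips. The set $K=\R^2\setminus\bigcup_nG^n_0$ is closed and connected, and we claim that $K_t=\R^2\setminus\bigcup_nG^n_t$. The right-hand side is a weak-set flow by the maximum principle. Conversely, every point of $G^n_t$ lies on one of the Angenent ovals
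$$
\cos k_n(x-a_n)=e^{k_n^2(t-1)}\big(\mu e^{-k_ny}+\epsilon e^{k_ny}\big),\qquad \mu\geq1,\ \epsilon>0.
$$
These are compact curve shortening flows that start inside $G^n_0$, so they avoid $K_t$. This proves the claim.

At time $t=1$ all the tips lie on the $x$-axis, where they have curvature $k_n\to\infty$. The boundary of the connected set $K_1$ consists of these grim reapers together with the closed ray $\{0\}\times[0,\infty)$, so it is not smooth.


\end{document}
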